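\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Landau's criterion in a 3D condensate]
{Landau's criterion for a particle in a 3D Gross--Pitaevskii condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a classical particle coupled to the three dimensional Gross--Pitaevskii equation by a repulsive potential cannot keep traveling faster than sound. For every mass, every coupling strength and every solution of finite energy, its mean speed over a time $T$ is at most $\sqrt2+O((\log T)^{-1/4})$. Earlier proofs of this friction effect were for models with a linear field equation. The same speed limit holds for any localized structure of the Gross--Pitaevskii flow. The proof rests on a virial identity whose weight is an almost convex sound wave adapted to the trajectory.

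At weak coupling the limit is sharp: traveling waves exist exactly for the speeds up to $\sqrt2$. Their perturbations solve a quadratic Schr\"odinger equation with electromagnetic potentials and a $|u|^2$ term. Away from the sonic speed, we show that they are stable in the energy topology and that perturbations decay locally in time average.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The subject of this paper is the following system on $\R^3$. It describes a particle of mass $m>0$ and position $X(t)$ immersed in a Bose--Einstein condensate:
\begin{equation}\label{sys}
\begin{cases}
i\partial_t\psi+\Delta\psi=(|\psi|^2-1)\psi+W(x-X(t))\psi,\\[2pt]
m\ddot X=\displaystyle\int_{\R^3}\nabla W(x-X(t))\,|\psi|^2\,dx .
\end{cases}
\end{equation}
Here $|\psi|\to1$ at infinity. The conserved Hamiltonian is
\begin{equation}\label{ham}
\mathcal H=\frac m2|\dot X|^2+\int_{\R^3}|\nabla\psi|^2+\frac12(|\psi|^2-1)^2+W(x-X)(|\psi|^2-1)\,dx .
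\end{equation}
Small oscillations around $\psi=1$ have frequency $|\xi|\sqrt{2+|\xi|^2}$, so the speed of sound is $\sqrt2$. Landau's criterion for superfluidity \cite{La} predicts two regimes. A weakly coupled subsonic particle should move without friction. A supersonic particle should be slowed down by the sound it emits.

Suppose that the particle is held on the trajectory $X=vt$ and that $\psi_v(x-vt)$ is a corresponding traveling wave. Setting $\psi=\psi_v(x-vt)(1+u)$ gives
\begin{equation}\label{quad}
i\partial_tu+\Delta u=-2\nabla\log\psi_v\cdot\nabla u+|\psi_v|^2\big(2\Re u+u^2+2|u|^2+|u|^2u\big).
\end{equation}
Equations obtained in this way from a traveling wave are the motivation given by T. L\'eger in \cite{L2} for the model $i\partial_tu+\Delta u=a\cdot\nabla u+Vu+u^2$. Building on \cite{GMS,L1}, he proved scattering for small potentials and small localized data. He left aside the term $|u|^2$, which is resonant at zero output frequency; on this term see X. Wang \cite{Wa}. Large electric potentials were later treated by F. Pusateri and A. Soffer \cite{PS}, and the nonlinearities $u^2,\bar u^2$ without weights by I. Bejenaru, V. Borges and T. Chan \cite{BBC}. For \eqref{quad} with $\psi_v=1$, scattering was proved by S. Gustafson, K. Nakanishi and T.-P. Tsai \cite{GNT} for localized data, and by Z. Guo, Z. Hani and K. Nakanishi \cite{GHN} under angular regularity. All of these are small data results. The supersonic regime of \eqref{sys} is not a small data problem, since the kinetic energy handed over to the field can be arbitrarily large.

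The system \eqref{sys} was proposed as a Hamiltonian model of friction by J. Fr\"ohlich, Z. Gang and A. Soffer \cite{FGS1}. Its long time behavior has been studied in limiting cases where the field equation is linear. The ideal gas is treated in \cite{FGS2}. In the Bogoliubov limit, J. Fr\"ohlich and Z. Gang proved, under suitable assumptions on the potential and the data, that subsonic motion is ballistic \cite{FG1} and that a supersonic particle decelerates \cite{FG2}. See also \cite{EFGSS,L3}. For the nonlinear field equation, the closest result that we know of is the theorem of P. Gravejat \cite{Gr}, extended by M. Mari\c s \cite{Ma}. It states that when $W=0$ there is no nonconstant supersonic traveling wave of finite energy. It concerns solutions of fixed shape and constant velocity.

Here we prove Landau's speed limit for the full system \eqref{sys}, with no smallness, symmetry or weighted assumption on the solution. We do not treat the quadratic terms as a perturbation. At zero output frequency, where they resonate, they have a sign, and this sign drives the proof. We then show that the limit is attained at weak coupling, and we prove a stability theorem for the subsonic waves.

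\subsection{Main results}
\subsubsection{Notations}
The potential $W$ is a real Schwartz function. We call it \emph{repulsive} if it is radial and nonincreasing in $|x|$. When smallness is needed we measure it by
\[
\|W\|_Y=\|\langle x\rangle^2W\|_{H^3}.
\]
We write
\[
e(\psi)=|\nabla\psi|^2+\tfrac12(|\psi|^2-1)^2,\qquad \E(\psi)=\int_{\R^3}e(\psi)\,dx .
\]
A \emph{finite energy solution} is a pair $\psi\in C(\R;H^1_{\rm loc})$, $X\in C^2(\R)$ that solves \eqref{sys} in the sense of distributions and satisfies
\[
E:=\sup_{t\in\R}\big(\E(\psi(t))+|\dot X(t)|^2\big)<\infty .
\]
Every datum in $(1+H^1)\times\R^3\times\R^3$ generates such a solution, and $E$ is then bounded in terms of $m$, $W$ and $\mathcal H$ (Lemma \ref{gwp}).

We set $\omega(r)=r\sqrt{2+r^2}$ for $r\in\R$, and $D=(\partial_t,\nabla)$. Thus $D^2\phi$ is a $4\times4$ matrix and $\nabla^2\phi$ is its spatial block. Inequalities between symmetric matrices are meant in the sense of quadratic forms, and a scalar stands for a multiple of the identity.

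\subsubsection{Main Theorem}
\begin{theorem}\label{main}
Let $m>0$ and let $W\neq0$ be repulsive. Every finite energy solution of \eqref{sys} satisfies, for all $t\in\R$ and $T\geq2$,
\begin{equation}\label{speed}
\frac{|X(t+T)-X(t)|}{T}\leq\sqrt2+\frac{C}{(\log T)^{1/4}},
\end{equation}
where $C$ depends only on $m$, $W$ and $E$. In particular $\limsup_{t\to\infty}|X(t)|/t\leq\sqrt2$.
\end{theorem}

\begin{remark}
Let $\nu$ be a unit vector and $0<\delta\leq1$. By \eqref{speed}, the inequality $\nu\cdot\dot X\geq\sqrt2+\delta$ cannot hold for a time longer than $\exp(C\delta^{-4})$. A supersonic particle must therefore give up its excess momentum to the condensate.
\end{remark}

The speed limit applies to anything that carries a definite amount of energy. The next statement includes the Gross--Pitaevskii equation itself, which is the case $W=0$.

\begin{theorem}\label{paths}
Let $W$ be repulsive or zero, and let $(\psi,X)$ be a finite energy solution. Let $T\geq2$ and $0<\delta\leq1$. Let $Z:[t_0,t_0+T]\to\R^3$ be $L$-Lipschitz with $|Z(t_0+T)-Z(t_0)|\geq(\sqrt2+\delta)T$. Then
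\[
\min_{t_0\leq t\leq t_0+T}\int_{|x-Z(t)|\leq1}e(\psi(t))\,dx\leq\frac{C(m,W,E,L)}{\delta^4\log T}.
\]
\end{theorem}

For a traveling wave this gives back the three dimensional case of \cite{Gr}. It also rules out supersonic breathers, and any other localized supersonic structure, however its shape varies in time.

We turn to the subsonic regime. No sign or symmetry condition on $W$ is needed there.

\begin{theorem}\label{sub}
{\rm(i)} There is $\eta_0>0$ with the following property. If $\|W\|_Y\leq\eta_0$, then for every $|v|\leq\sqrt2$ there is a nowhere vanishing $\psi_v$ such that $(\psi_v(x-vt),vt)$ is a finite energy solution of \eqref{sys}. For $|v|<\sqrt2$ we have $\psi_v\in1+H^3$.

{\rm(ii)} Given $m>0$ and $v_*<\sqrt2$, there are $\eta_1,\varepsilon_1,\alpha,C>0$ such that the following holds when $\|W\|_Y\leq\eta_1$. Consider the solution with data
\[
\dot X(0)=v_0,\qquad\psi(0,X(0)+y)=\psi_{v_0}(y)\,w_0(y),
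\]
where $|v_0|\leq v_*$, $w_0\in1+H^1$ and $\E(w_0)=\varepsilon^2\leq\varepsilon_1^2$. Define $w$ by
\[
\psi(t,X(t)+y)=\psi_{\dot X(t)}(y)\,w(t,y).
\]
Then for all $t\in\R$ and $T\geq1$,
\begin{gather}
|\dot X(t)-v_0|^2+\E(w(t))\leq C\varepsilon^2,\label{orb}\\
\frac1T\int_t^{t+T}\Big(|\ddot X(s)|^2+\int_{\R^3}\frac{e(w(s))}{\jy^{\alpha}}\,dy\Big)\,ds\leq\frac{C\varepsilon^2}{T^{\alpha}}.\label{relax}
\end{gather}
\end{theorem}

Theorems \ref{main} and \ref{sub}(i) together identify the critical velocity.

\begin{corollary}
Let $W\neq0$ be repulsive with $\|W\|_Y\leq\eta_0$, and let $v\in\R^3$. There is a finite energy solution with $X(t)/t\to v$ as $t\to\infty$ if and only if $|v|\leq\sqrt2$.
\end{corollary}

\begin{remark}
Some hypothesis on $W$ is needed in Theorem \ref{main}. For any supersonic speed there are arbitrarily small nonzero potentials in $C_c^\infty$ that travel at that speed without friction (Proposition \ref{cloak}).
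\end{remark}

\begin{remark}
The bounds \eqref{speed} and \eqref{relax} concern time averages. We do not prove that $\dot X(t)$ converges, or that the radiation scatters. In this respect our conclusions are weaker than those known for the linear field models. We do not expect the rates to be optimal.
\end{remark}

\subsection{Set-up and general idea of the proof}
\subsubsection{The acoustic equation}
Take $W=0$ for a moment. The function $n=|\psi|^2-1$ satisfies exactly
\[
(\partial_t^2-2\Delta+\Delta^2)n=2\sum_{k,l}\partial_k\partial_lS_{kl},
\]
where the matrix $S$ is nonnegative and has trace comparable to $e(\psi)$. This is Lighthill's form of the fluid equations \cite{Li}. The sign of the momentum flux was used with test functions by T. Sideris \cite{Si} to prove blow-up for compressible fluids. We pair the equation with a solution $\phi$ of the linear equation, and obtain a quantity that increases if $\phi$ is convex. A particle with a repulsive potential adds two terms of the same sign.

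\subsubsection{A convex sound wave}
At low frequency $\phi$ solves the wave equation, which has the convex solution
\[
\int_{S^2}|x\cdot\nu-\sqrt2\,t|\,d\nu .
\]
Its Hessian has size $1/|x|$ for $|x|>\sqrt2|t|$ and vanishes for $|x|<\sqrt2|t|$. It therefore detects supersonic trajectories only, and its integral along them diverges logarithmically. That the obstruction sits at low frequency on the sonic cone was already the key point in \cite{Gr}.

\subsubsection{Summing along the trajectory}
This wave has infinite energy, so we remove its frequencies below $1/R$. This destroys convexity and leaves boundary terms of size $R^{3/2}$, far larger than the gain $\log R$. The remedy is to add up copies centered at a positive fraction of the points of the trajectory. We choose these points so that sound cannot travel from one to another. Then three things happen:
\begin{itemize}
\item the copies are almost orthogonal, so the boundary terms are $O(R^2\sqrt T)$;
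\item the negative parts of the Hessians add up to a bounded function;
\item the positive parts add up to $\log R$ along the trajectory.
\end{itemize}
We arrive at $T\log R\lesssim T+R^2\sqrt T$, which fails for $R=T^{1/5}$ and $T$ large.

\subsubsection{The subsonic regime}
Below the speed of sound, the energy in the moving frame is coercive, which gives \eqref{orb}. For \eqref{relax} we use a second virial identity, in the spirit of \cite{KMM}. Its weight decays slowly enough for the nonlinear terms and the electromagnetic terms of \eqref{quad} to be absorbed by the quadratic ones.

\subsection{Organization of the paper}
Section \ref{s:virial} contains the conservation laws and the first virial identity. The weight is built in Section \ref{s:weight}, and Theorems \ref{main} and \ref{paths} are proved in Section \ref{s:speed}. Section \ref{s:tw} constructs the traveling waves and Section \ref{s:stab} proves their stability. Two oscillatory integral bounds and the Cauchy theory are placed in the appendices.

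\section{Conservation laws and the virial identity}\label{s:virial}

\subsection{Known results}
The following lemma is standard; for $W=0$ see \cite{BS}. We recall the proof in Appendix \ref{a:wp}.

\begin{lemma}\label{gwp}
The system \eqref{sys} is globally well posed for $(\psi,X,\dot X)\in(1+H^1)\times\R^3\times\R^3$, and $H^2$ regularity of $\psi-1$ persists. The Hamiltonian \eqref{ham} and the momentum
\[
\mathcal P=m\dot X+\int\Im\big((\bar\psi-1)\nabla\psi\big)\,dx
\]
are conserved. Moreover $m|\dot X|^2+\E(\psi)\leq2\mathcal H+2\|W\|_{L^2}^2$.
\end{lemma}

Set $V=W(x-X(t))$ and
\[
n=|\psi|^2-1,\qquad j=\Im(\bar\psi\nabla\psi),\qquad S_{kl}=\tfrac12n^2\delta_{kl}+2\Re(\partial_k\psi\,\partial_l\bar\psi).
\]
Then $S\geq0$ and $e(\psi)\leq\operatorname{tr}S\leq3e(\psi)$. Since $|j|\leq(1+|n|)|\nabla\psi|$, the current $j$ is bounded in $L^1+L^2$.

\begin{lemma}\label{local}
Every finite energy solution satisfies, in the sense of distributions,
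\begin{equation}\label{hydro}
\partial_tn+2\div j=0,\qquad\partial_tj+\nabla n-\tfrac12\nabla\Delta n+\div S=-|\psi|^2\nabla V .
\end{equation}
\end{lemma}
\begin{proof}
A solution of $i\partial_t\psi+\Delta\psi=F$ that is smooth in $x$ satisfies
\begin{gather*}
\partial_t|\psi|^2+2\div j=2\Im(\bar\psi F),\\
\partial_tj-\tfrac12\nabla\Delta|\psi|^2+2\div\Re(\nabla\psi\otimes\nabla\bar\psi)=2\Re(\bar F\nabla\psi)-\nabla\Re(\bar\psi F).
\end{gather*}
In our case $F=(n+V)\psi\in C(\R;L^2_{\rm loc})$, because $H^1_{\rm loc}\subset L^6_{\rm loc}$. We may therefore mollify in $x$ and pass to the limit in both identities. The first right-hand side vanishes. The second equals $-\nabla(n+\frac12n^2)-|\psi|^2\nabla V$.
\end{proof}

\subsection{The virial identity}
Let $\phi\in C^2(\R;\mathcal S(\R^3))$ be a real solution of
\begin{equation}\label{lin}
\partial_t^2\phi-2\Delta\phi+\Delta^2\phi=0,
\end{equation}
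and define
\[
I(t)=\int\big(j\cdot\nabla\phi-\tfrac12n\,\partial_t\phi\big)\,dx+m\big(\partial_t\phi+\dot X\cdot\nabla\phi\big)(t,X(t)).
\]
Clearly
\begin{equation}\label{Ibound}
|I(t)|\leq C(m,E)\big(\|D\phi(t)\|_{L^2}+\|D\phi(t)\|_{L^\infty}\big).
\end{equation}

\begin{lemma}\label{virial}
Let $W$ be repulsive or zero. With $\gamma=(1,\dot X)$,
\begin{equation}\label{vir}
\begin{split}
I'(t)={}&\int\operatorname{tr}(S\,\nabla^2\phi)\,dx+m\,D^2\phi(t,X)[\gamma,\gamma]\\
&+\int|\psi(t,X+y)|^2\,\frac{|\nabla W(y)|}{|y|}\int_0^1\nabla^2\phi(t,X+sy)[y,y]\,ds\,dy .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{hydro}, the derivative of the integral in $I$ is
\[
-\frac12\int n\,(\partial_t^2\phi-2\Delta\phi+\Delta^2\phi)+\int\operatorname{tr}(S\,\nabla^2\phi)-\int|\psi|^2\nabla V\cdot\nabla\phi .
\]
The first term vanishes by \eqref{lin}. By the equation for $X$, the derivative of the other part of $I$ is
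\[
m\,D^2\phi(t,X)[\gamma,\gamma]+\nabla\phi(t,X)\cdot\int|\psi|^2\nabla V .
\]
The two terms containing $\nabla V$ combine into the last term of \eqref{vir}. Indeed $-\nabla W(y)=|\nabla W(y)|\,y/|y|$, and $\nabla\phi(X+y)-\nabla\phi(X)=\int_0^1\nabla^2\phi(X+sy)\,y\,ds$.
\end{proof}

Fix $r_0\geq1$. If $W\neq0$, take it so large that $\nabla W$ does not vanish identically on $\{|y|\leq r_0\}$. Define
\[
\sigma(t,z)=\int_{|x-z|\leq r_0}e(\psi(t))\,dx+\mathbf 1_{z=X(t)}\int_{|y|\leq r_0}|\psi(t,z+y)|^2\,|y|\,|\nabla W(y)|\,dy .
\]
This function is bounded in terms of $W$ and $E$. At each point either $|\psi|^2\geq\frac12$ or $e(\psi)\geq\frac18$. Hence, when $W\neq0$,
\begin{equation}\label{sigma}
\sigma(t,X(t))\geq\int_{|y|\leq r_0}\min\big(\tfrac18,\tfrac12|y||\nabla W(y)|\big)\,dy=:c_W>0 .
\end{equation}

\begin{corollary}\label{lower}
Let $B,\Lambda\geq0$ and $z\in\R^3$. Suppose that at time $t$ we have $D^2\phi\geq-B$ on $\R^3$, and $\nabla^2\phi\geq\Lambda-B$ on $\{|x-z|\leq r_0\}$. Then
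\[
I'(t)\geq\Lambda\,\sigma(t,z)-C(m,W,E)\,B .
\]
\end{corollary}
\begin{proof}
Insert these bounds in \eqref{vir}. Use that $S\geq0$ and that
\[
\int\operatorname{tr}S\,dx+m|\gamma|^2+\int|\psi(t,X+y)|^2|y||\nabla W(y)|\,dy\leq C(m,W,E).\qedhere
\]
\end{proof}

\section{Construction of the weight}\label{s:weight}
In this section $R$ is large and $R^{-1/2}\leq\delta\leq1$. Implicit constants do not depend on $R$, $T$ or $\delta$.

\subsection{The elementary wave}
Let $\beta_1$ be the convolution with itself of a nonzero, even, nonnegative function in $C_c^\infty(-\frac12,\frac12)$. Then
\[
k(s)=\frac1{2\pi}\int e^{isr}\beta_1(r)\,dr
\]
is nonnegative on $\R$ and positive on $[-1,1]$. Let $\beta_2\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Put
\[
\beta(r)=\beta_1(R^{1/2}r)\big(1-\beta_2(Rr)\big).
\]
This function is supported in $R^{-1}\leq|r|\leq R^{-1/2}$. It satisfies $|\beta^{(l)}(r)|\lesssim_l|r|^{-l}$ and $\|\beta'\|_{L^1}\lesssim1$. Define
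\begin{equation}\label{Phi}
\begin{split}
\Phi(t,x)&=-\frac1{2\pi}\int_{S^2}\int_\R e^{i(r\,x\cdot\nu-t\omega(r))}\frac{\beta(r)}{r^2}\,dr\,d\nu\\
&=-\frac1\pi\int_{\R^3}e^{ix\cdot\xi}\cos(t\omega(|\xi|))\frac{\beta(|\xi|)}{|\xi|^4}\,d\xi .
\end{split}
\end{equation}
By the second formula, $\Phi$ is a real solution of \eqref{lin} in $C^\infty(\R;\mathcal S)$. We compare its Hessian with the nonnegative matrix
\[
K(t,x)=R^{-1/2}\int_{S^2}k\big(R^{-1/2}(x\cdot\nu-\sqrt2\,t)\big)\,(-\sqrt2,\nu)\otimes(-\sqrt2,\nu)\,d\nu .
\]

\begin{lemma}\label{elem}
We have
\begin{align}
|D^2\Phi(t,x)-K(t,x)|&\lesssim R^{-1}&&\text{if }|t|\leq R,\label{e1}\\
|D^2\Phi(t,x)|&\lesssim|t|^{-1}&&\text{if }|t|\geq1,\label{e2}\\
|D^2\Phi(t,x)|&\lesssim\delta^{-4}R\,|x|^{-2}&&\text{if }|x|\geq(\sqrt2+\delta/2)|t|.\label{e3}
\end{align}
\end{lemma}
\begin{proof}
With $\Theta=(-\sqrt{2+r^2},\nu)$, the first formula in \eqref{Phi} gives
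\begin{equation}\label{hess}
D^2\Phi=\frac1{2\pi}\int_{S^2}\int_\R e^{i(r\,x\cdot\nu-t\omega(r))}\beta(r)\,\Theta\otimes\Theta\,dr\,d\nu .
\end{equation}
Let $|t|\leq R$. Dropping the term with $\beta_2$ costs $O(R^{-1})$. Replacing $\omega(r)$ by $\sqrt2\,r$ and $\Theta$ by $(-\sqrt2,\nu)$ then costs at most a constant times
\[
\int_{|r|\leq R^{-1/2}}(|t||r|^3+r^2)\,dr\lesssim R^{-1}.
\]
What is left is $K$, which proves \eqref{e1}.

Each entry of \eqref{hess} has the form $\int_{S^2}p(\nu)g(t,x\cdot\nu)\,d\nu$. Here $p$ is a monomial of degree at most two and $g$ is as in Lemma \ref{oned}. If $|x|\leq|t|$, then \eqref{e2} follows from the first bound of that lemma. If $|x|\geq|t|$, spherical coordinates around $x$ turn the entry into
\[
\int_{-1}^1\tilde p(\mu)\,g(t,|x|\mu)\,d\mu,
\]
where $\tilde p$ is a polynomial of degree at most two with bounded coefficients. We integrate by parts in $\mu$ and use the second bound of Lemma \ref{oned}. The result is $O(|x|^{-1})$, and \eqref{e2} follows.

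Finally, \eqref{e3} follows from the second formula in \eqref{Phi} and Lemma \ref{nonstat} with $p=2$.
\end{proof}

\subsection{Superposition along a supersonic set}
Let $T\geq R$ and let $Z:[0,T]\to\R^3$ be $L$-Lipschitz. Let $\Sigma\subset[0,T]$ be a closed set such that
\begin{equation}\label{spacelike}
|Z(s)-Z(s')|\geq(\sqrt2+\delta)|s-s'|\qquad\text{for all }s,s'\in\Sigma .
\end{equation}
Our weight is the solution of \eqref{lin} given by
\begin{equation}\label{weight}
\phi(t,x)=\int_\Sigma\Phi(t-s,x-Z(s))\,ds .
\end{equation}
The next three lemmas prove the three properties announced in the introduction.

\begin{lemma}\label{size}
For all $t$ we have $\|D\phi(t)\|_{L^2}+\|D\phi(t)\|_{L^\infty}\lesssim\delta^{-1}R^2\sqrt T$.
\end{lemma}
\begin{proof}
By Bernstein's inequality it is enough to bound the $L^2$ norm. Plancherel's theorem gives
\begin{align*}
\|D\phi(t)\|_{L^2}^2&\lesssim\sum_\pm\int\frac{\beta(|\xi|)^2}{|\xi|^6}\Big|\int_\Sigma e^{i(Z(s)\cdot\xi\pm s\omega(|\xi|))}\,ds\Big|^2d\xi\\
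&=\sum_\pm\iint_{\Sigma\times\Sigma}Q_\pm\big(s-s',Z(s)-Z(s')\big)\,ds\,ds',
\end{align*}
where $Q_\pm(t,x)=\int e^{i(x\cdot\xi\pm t\omega(|\xi|))}\beta(|\xi|)^2|\xi|^{-6}\,d\xi$. By \eqref{spacelike} we may apply Lemma \ref{nonstat} with $p=6$. The last integrand is therefore bounded by a constant times
\[
\min\big(R^3,\ \delta^{-4}R^5|s-s'|^{-2}\big).
\]
Its integral in $s'$ is $O(\delta^{-2}R^4)$.
\end{proof}

\begin{lemma}\label{convex}
For all $(t,x)\in\R\times\R^3$,
\[
D^2\phi(t,x)\geq\int_{\Sigma\cap\{|t-s|\leq R\}}K(t-s,x-Z(s))\,ds-C\log(2/\delta).
\]
\end{lemma}
\begin{proof}
By \eqref{e1}, the times $|t-s|\leq R$ contribute the integral of $K$ up to an error $O(1)$. We split the remaining times into two classes.

\smallskip\noindent
\underline{Case 1: $|x-Z(s)|\geq(\sqrt2+\delta/2)|t-s|$.}
By \eqref{e2} and \eqref{e3}, these times contribute at most a constant times
\[
\int_R^\infty\min\Big(\frac1\tau,\frac{R}{\delta^4\tau^2}\Big)\,d\tau\lesssim\log(2/\delta).
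\]

\noindent
\underline{Case 2: $|x-Z(s)|<(\sqrt2+\delta/2)|t-s|$.}
Let $s,s'$ be two such times on the same side of $t$, with $\tau=|t-s|\leq\tau'=|t-s'|$. By \eqref{spacelike},
\[
(\sqrt2+\delta)(\tau'-\tau)\leq|Z(s)-Z(s')|\leq(\sqrt2+\delta/2)(\tau+\tau').
\]
Hence $\tau'\leq10\tau/\delta$. On each side of $t$, the values of $|t-s|$ thus lie in a single interval $[\tau_0,10\tau_0/\delta]$ with $\tau_0\geq R$. By \eqref{e2} they contribute $O(\log(2/\delta))$.
\end{proof}

\begin{lemma}\label{gain}
Assume that $R\geq4r_0^2$, and set
\[
\Lambda(t)=\int_{\Sigma\cap\{R^{1/2}\leq|t-s|\leq R\}}\frac{ds}{|t-s|}.
\]
There is $c_L>0$ such that for $t\in\Sigma$ and $|x-Z(t)|\leq r_0$,
\begin{equation}\label{g1}
\nabla^2\phi(t,x)\geq c_L\,\delta\,\Lambda(t)-C\log(2/\delta).
\end{equation}
Moreover
\begin{equation}\label{g2}
\int_\Sigma\Lambda(t)\,dt\geq\frac{|\Sigma|^2}{4T}\log R-2T .
\end{equation}
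\end{lemma}
\begin{proof}
Let $s\in\Sigma$ with $R^{1/2}\leq|t-s|\leq R$. Put $z=Z(t)-Z(s)$ and $\mu_0=\sqrt2(t-s)/|z|$, so that
\[
\sqrt2/L\leq|\mu_0|\leq\sqrt2/(\sqrt2+\delta).
\]
Consider the directions $\nu$ for which $\mu=\nu\cdot z/|z|$ satisfies
\[
|\mu|\leq|\mu_0|,\qquad|\mu-\mu_0|\leq\frac{R^{1/2}}{2|z|}.
\]
For these directions $|(x-Z(s))\cdot\nu-\sqrt2(t-s)|\leq R^{1/2}$, so the factor $k$ in the definition of $K$ is bounded below. Also $|\mu|\geq|\mu_0|/2$. The average of $\nu\otimes\nu$ over a circle on which $\mu$ is constant has eigenvalues $\mu^2$ and $(1-\mu^2)/2$. Both are $\gtrsim_L\delta$. Hence the spatial block of $K(t-s,x-Z(s))$ is $\gtrsim_L\delta/|z|\gtrsim_L\delta/|t-s|$. Since $K\geq0$ for all other $s$, Lemma \ref{convex} gives \eqref{g1}.

For $\tau\leq T$, cover $[0,T]$ by at most $2T/\tau$ disjoint intervals of length $\tau$. By the Cauchy--Schwarz inequality,
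\[
\big|\{(t,s)\in\Sigma^2:|t-s|\leq\tau\}\big|\geq\frac{|\Sigma|^2\tau}{2T}.
\]
Multiply by $\tau^{-2}$ and integrate over $R^{1/2}\leq\tau\leq R$. This gives
\[
\iint_{\Sigma^2}\frac{\mathbf 1_{|t-s|\leq R}}{\max(|t-s|,R^{1/2})}\,ds\,dt\geq\frac{|\Sigma|^2}{4T}\log R .
\]
The region $|t-s|\leq R^{1/2}$ contributes at most $2T$, and \eqref{g2} follows.
\end{proof}

\section{Bounding the mean speed}\label{s:speed}
A path that is supersonic on average may be slow or turn back at times. The following form of the rising sun argument extracts a large set on which \eqref{spacelike} holds.

\begin{lemma}\label{sun}
Let $0<\delta\leq1$. Let $Z:[0,T]\to\R^3$ be $L$-Lipschitz with $|Z(T)-Z(0)|\geq(\sqrt2+2\delta)T$. There is a closed set $\Sigma\subset[0,T]$ that satisfies \eqref{spacelike} and $|\Sigma|\geq\delta T/(L+3)$.
\end{lemma}
\begin{proof}
Let $\nu$ be the direction of $Z(T)-Z(0)$. Set $f(t)=\nu\cdot Z(t)-(\sqrt2+\delta)t$ and
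\[
\Sigma=\big\{t\in[0,T]:f(t)=\max_{[0,t]}f\big\}.
\]
The function $f$ is nondecreasing on $\Sigma$, which gives \eqref{spacelike}. The first time at which $f$ reaches a given level in $[f(0),f(T)]$ belongs to $\Sigma$. Thus $f(\Sigma)$ contains an interval of length $\delta T$. Since $f$ is $(L+3)$-Lipschitz, the bound on $|\Sigma|$ follows.
\end{proof}

\begin{proposition}\label{core}
Let $W$ be repulsive or zero, and let $(\psi,X)$ be a finite energy solution. Let $T\geq2$, and let $Z$ and $\delta$ be as in Lemma \ref{sun}. Then
\[
\sigma_0:=\inf_{0\leq t\leq T}\sigma(t,Z(t))\leq\frac{C(m,W,E,L)}{\delta^4\log T}.
\]
\end{proposition}
\begin{proof}
Constants may now depend on $m,W,E,L$. Since $\sigma_0\lesssim1$, we may assume that $T$ is large and that $\delta\geq T^{-1/10}$. Take $R=T^{1/5}$, so that $\delta\geq R^{-1/2}$. Let $\Sigma$ be given by Lemma \ref{sun} and $\phi$ by \eqref{weight}.

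By \eqref{Ibound} and Lemma \ref{size},
\[
|I(0)|+|I(T)|\lesssim\delta^{-1}T^{9/10}\leq T .
\]
By Lemma \ref{convex}, \eqref{g1} and Corollary \ref{lower},
\[
I'(t)\geq c_L\,\delta\,\sigma_0\,\mathbf 1_\Sigma(t)\Lambda(t)-C\log(2/\delta).
\]
Integrate over $[0,T]$, and use \eqref{g2} together with $|\Sigma|\gtrsim\delta T$. We obtain
\[
\sigma_0\,\delta^3\,T\log T\lesssim T\log(2/\delta)\lesssim T/\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{paths}]
By time translation we may work on $[0,T]$. Theorem \ref{paths} is Proposition \ref{core} with $\delta/2$ in place of $\delta$.

For Theorem \ref{main} take $Z=X$ and $L=\sqrt E$. If $|X(T)-X(0)|\geq(\sqrt2+2\delta)T$ with $0<\delta\leq1$, then \eqref{sigma} and Proposition \ref{core} give $c_W\,\delta^4\log T\leq C$. This proves \eqref{speed} for large $T$. For bounded $T$ it follows from $|\dot X|\leq\sqrt E$.
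\end{proof}

\section{Traveling waves}\label{s:tw}
We look for $\psi_v=(1+a)e^{i\theta}$ with $a,\theta$ real, and we write $b=\nabla\theta$ and $\rho=(1+a)^2$. The first equation of \eqref{sys} becomes
\begin{gather}
\div\big(\rho\,(2b-v)\big)=0,\label{tw1}\\
\Delta a+(1+a)(v\cdot b-|b|^2)=(\rho-1+W)(1+a).\label{tw2}
\end{gather}
If $a,b\in H^3$, the second equation of \eqref{sys} then holds automatically. Indeed, multiplying \eqref{tw2} by $2\partial_ka$ and using \eqref{tw1}, we get
\begin{equation}\label{noforce}
\int W\partial_k\rho=\int(\rho-1)(2b-v)\cdot\partial_kb=-2\int b\cdot\partial_kb=0 .
\end{equation}

\subsection{Existence up to the speed of sound}
\begin{proof}[Proof of Theorem \ref{sub}{\rm(i)}]
Let $\Pi=\nabla\Delta^{-1}\div$, and let $M_v$ be the Fourier multiplier with symbol
\[
M_v(\xi)=\Big(2+|\xi|^2-\frac{(v\cdot\xi)^2}{|\xi|^2}\Big)^{-1}.
\]
Equations \eqref{tw1} and \eqref{tw2} follow from the fixed point system
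\begin{equation}\label{fix}
a=M_v(v\cdot\Pi N_1+N_2),\qquad b=\Pi\big(v\,M_v(v\cdot\Pi N_1+N_2)+N_1\big),
\end{equation}
where
\begin{align*}
N_1&=\tfrac12a^2v-(2a+a^2)b,\\
N_2&=a\,v\cdot b-(1+a)(|b|^2+W)-3a^2-a^3 .
\end{align*}
Let $|v|\leq\sqrt2$, and let $\gamma$ be the angle between $\xi$ and an axis containing $v$. Then $0<M_v(\xi)\leq(2\sin^2\gamma+|\xi|^2)^{-1}$. The integral of $M_v^2$ over the sphere $|\xi|=r$ is therefore bounded uniformly in $r\leq1$. Hence $M_v\in L^2(|\xi|\leq1)$ uniformly in $v$, a fact also used in \cite{BGS}. It follows that
\[
\|M_vf\|_{H^3}+\|M_v\Pi f\|_{H^3}\lesssim\|f\|_{L^1}+\|f\|_{H^3}.
\]
Products map $H^3\times H^3$ into $L^1\cap H^3$. Thus \eqref{fix} is a contraction on a ball of radius $C\|W\|_Y$ in $H^3$, provided that $\|W\|_Y\leq\eta_0$ with $\eta_0$ independent of $v$. The field $b$ is the gradient of some $\theta\in\dot H^1$, and $\psi_v$ has finite energy and does not vanish.

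If $|v|<\sqrt2$, the symbol $M_v$ is bounded, and so is $\hat b$. Since $|\xi|^{-1}\in L^2_{\rm loc}$, we get $\theta\in L^2$ and $\psi_v\in1+H^3$.
\end{proof}

\begin{lemma}\label{profile}
Let $v^*<\sqrt2$ and let $\eta=\|W\|_Y$ be small in terms of $v^*$. Then $\lambda_v=\log(1+a)+i\theta$ is of class $C^1$ in $v$ for $|v|\leq v^*$, and
\begin{gather*}
\big\|\jy\big(|\rho-1|+|\nabla\lambda_v|\big)\big\|_{L^\infty}\lesssim\eta,\\
\|\partial_v\lambda_v\|_{H^3}+\|\jy\nabla\partial_v\lambda_v\|_{L^2}+\|\jy\Re\partial_v\lambda_v\|_{H^2}\lesssim\eta .
\end{gather*}
\end{lemma}
\begin{proof}
Consider the algebra with norm $\|\jy f\|_{H^3}\sim\|\langle\xi\rangle^3\hat f\|_{H^1}$. By Hardy's inequality in $\xi$, any symbol $M$ with $|M|+|\xi||\nabla M|\lesssim1$ acts boundedly on it. This applies to $\Pi$, to $M_v$ and to the derivatives of $M_v$ in $v$. So \eqref{fix} is also a contraction in this algebra, smooth in $v$, and it has the same fixed point. Hence $a,b,\partial_va,\partial_vb$ are $O(\eta)$ in this norm. Hardy's inequality in $\xi$ also gives $\|\partial_v\theta\|_{L^2}\lesssim\|\jy\partial_vb\|_{L^2}$. The lemma now follows from Sobolev embedding.
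\end{proof}

\subsection{Potentials without friction}
\begin{proposition}\label{cloak}
For every $|v|>\sqrt2$ there are nonzero $W\in C_c^\infty$, with $\|W\|_Y$ arbitrarily small, for which \eqref{sys} has a finite energy solution with $X=vt$.
\end{proposition}
\begin{proof}
Assume that $v$ points along the first axis. Take a small nonzero $\theta\in C_c^\infty$ that is odd in $y_1$. The first component of $v-2\nabla\theta$ is then bounded below. So the transport equation \eqref{tw1} has a unique solution $\rho$ equal to $1$ for $y_1\ll0$, and it is smooth and positive. Its reflection in $y_1$ solves the same equation and agrees with it on $\{y_1=0\}$. Hence $\rho$ is even in $y_1$, and $\rho-1\in C_c^\infty$.

Define $W$ by \eqref{tw2}. Then $W\in C_c^\infty$, it tends to $0$ when $\theta$ is scaled to $0$, and \eqref{noforce} holds. Finally $W\neq0$ by Theorem \ref{paths}.
\end{proof}

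\section{Stability of the subsonic waves}\label{s:stab}
In this section we prove Theorem \ref{sub}(ii). Fix $v_*<v^*<\sqrt2$ and put $\eta=\|W\|_Y$. Constants may depend on $m$, $v_*$ and $v^*$, but not on $\alpha\in[0,\frac12]$. From now on $n$ and $j$ denote $|w|^2-1$ and $\Im(\bar w\nabla w)$.

\subsection{Separating the phase}
A function $w\in1+H^1$ of small energy may vanish, so we remove only the slowly varying part of its phase. Let $P$ be convolution with a nonnegative function in $C_c^\infty$ of integral one. If $\E(w)\lesssim\varepsilon^2$, then $\|Pw-1\|_{L^\infty}\lesssim\|w-1\|_{L^6}\lesssim\varepsilon$. We may therefore define
\[
\varphi=\arg Pw,\qquad w=e^{i\varphi}(1+u),\qquad u=u_1+iu_2,\qquad\vartheta=\varphi+u_2 .
\]
A computation gives
\begin{gather}
e^{-i\varphi}\nabla w=\nabla u_1+i\nabla\vartheta+iu\nabla\varphi,\qquad n=2u_1+|u|^2,\label{id1}\\
j=\nabla(\vartheta-u_1u_2)+2u_1\nabla\vartheta+|u|^2\nabla\varphi .\label{id2}
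\end{gather}
The speed of sound enters through the inequality
\begin{equation}\label{sound}
|2u_1\,v\cdot\nabla\vartheta|\leq\frac{|v|}{\sqrt2}\big(|\nabla\vartheta|^2+2u_1^2\big).
\end{equation}

\begin{lemma}\label{phase}
Let $w\in1+H^1$ with $\E(w)\lesssim\varepsilon^2\ll1$. Let $\chi=\jy^{-\alpha}$ and $N=\int\chi\,e(w)$. Then $\|\varphi\|_{W^{1,\infty}}\lesssim\varepsilon$, and
\begin{gather}
\int\chi\big(|u|^2+|\nabla u|^2+|\nabla\varphi|^2+\jy^{-2}\varphi^2\big)\lesssim N,\label{p1}\\
\int\chi|u|^3\lesssim\varepsilon N,\qquad\int\chi|u|^4\lesssim\varepsilon^2N,\label{p2}\\
\int\chi\big(|\nabla u_1|^2+|\nabla\vartheta|^2+2u_1^2\big)=(1+O(\varepsilon))N .\label{p3}
\end{gather}
\end{lemma}
\begin{proof}
Write $\|\cdot\|_\chi$ for the norm of $L^2(\chi\,dy)$, and set $f=w-Pw$. The weight $\chi$ is essentially constant at unit scale, so
\[
\|f\|_\chi+\|\nabla f\|_\chi+\|\nabla Pw\|_\chi\lesssim N^{1/2}.
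\]
We also have $|\nabla\varphi|\lesssim|\nabla Pw|\lesssim\varepsilon$. By Sobolev embedding,
\[
\||f|^2\|_\chi\leq\|f\|_{L^4}\|\chi^{1/2}f\|_{L^4}\lesssim\varepsilon N^{1/2}.
\]
The identities
\[
|Pw|^2-1=n-2\Re(\bar fPw)-|f|^2,\qquad u=|Pw|-1+e^{-i\varphi}f
\]
now give the first three terms of \eqref{p1}. The last term is Hardy's inequality, which follows from $\div(y\jy^{-2-\alpha})\geq(1-\alpha)\jy^{-2-\alpha}$.

The case $\alpha=0$ shows that $\|u\|_{H^1}\lesssim\varepsilon$. Then \eqref{p2} follows from Sobolev embedding as above, and \eqref{p3} follows from \eqref{id1}.
\end{proof}

\subsection{Energy estimate}
\begin{proof}[Proof of \eqref{orb}]
Let $\Psi(t,y)=\psi(t,X(t)+y)$. By Lemma \ref{gwp}, the quantity
\[
\mathcal H-v_0\cdot\mathcal P+\frac m2|v_0|^2=\frac m2|\dot X-v_0|^2+F(\Psi)
\]
is conserved, where
\[
F(\Psi)=\E(\Psi)+\int W(|\Psi|^2-1)-v_0\cdot\int\Im\big((\bar\Psi-1)\nabla\Psi\big).
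\]
We split $F$ as in \cite{LM}. Let $\rho,b$ belong to $\psi_{v_0}$, and put $J=\rho(2b-v_0)$. Expand $F(\psi_{v_0}w)$ for $w\in1+C_c^\infty$. After an integration by parts, the terms linear in $n$ cancel by \eqref{tw2}. The terms containing $j$ add up to $\int J\cdot j$. Since $\div J=0$, we find
\[
F(\psi_{v_0}w)-F(\psi_{v_0})=\int\rho|\nabla w|^2+\frac12\rho^2n^2+J\cdot\Im\big((\bar w-1)\nabla w\big).
\]
By density this holds for all $w\in1+H^1$.

Suppose that $\E(w)$ is small. By \eqref{id2},
\[
\Im\big((\bar w-1)\nabla w\big)=2u_1\nabla\vartheta+|u|^2\nabla\varphi+\nabla(\vartheta-u_1u_2-\Im w).
\]
The function in the last parentheses is at least quadratic in $(u,\varphi)$ and lies in $W^{1,1}$. Its gradient therefore integrates to zero against $J$. We have $\rho=1+O(\eta)$ and $J=-v_0+O(\eta)$. So \eqref{sound} and Lemma \ref{phase} with $\alpha=0$ give
\[
\Big(1-\frac{|v_0|}{\sqrt2}-C\eta-C\E(w)^{1/2}\Big)\E(w)\leq F(\psi_{v_0}w)-F(\psi_{v_0})\leq C\E(w).
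\]
A continuity argument yields $|\dot X-v_0|^2+\E(\Psi/\psi_{v_0})\lesssim\varepsilon^2$ for all times. In particular $|\dot X|\leq v^*$. Finally
\[
\Psi/\psi_{\dot X}=e^{\lambda_{v_0}-\lambda_{\dot X}}\,\Psi/\psi_{v_0},
\]
and $\|\lambda_{v_0}-\lambda_{\dot X}\|_{H^3}\lesssim\eta\varepsilon$ by Lemma \ref{profile}. This proves \eqref{orb}.
\end{proof}

\subsection{Local decay}
\begin{proof}[Proof of \eqref{relax}]
By Lemma \ref{gwp} and approximation, we may assume that $w_0\in1+H^2$. This justifies the computations below. Write $v=\dot X(t)$, $\lambda=\lambda_v$, $\rho=|\psi_v|^2$, $\dot\lambda=\dot v\cdot\partial_v\lambda_v$ and $\partial=\partial_t-v\cdot\nabla$. Then
\begin{equation}\label{eqw}
i\partial w+\Delta w-nw=G,\qquad G=-2\nabla\lambda\cdot\nabla w+(\rho-1)nw-i\dot\lambda w .
\end{equation}
By \eqref{noforce} we have $m\dot v=\int\rho\,n\nabla W$. With $N=N(t)$ as in Lemma \ref{phase}, this gives
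\begin{equation}\label{acc}
|\dot v|\lesssim\eta N^{1/2}\lesssim\varepsilon .
\end{equation}
Applying $P$ to \eqref{eqw}, we also get $\|\partial\varphi\|_{L^\infty}\lesssim\varepsilon$.

Let $\zeta\in C_c^\infty$ satisfy $0\leq\zeta\leq1$ and equal $1$ on the unit ball. Set
\[
\chi_T=\chi\,\zeta(y/T),\qquad A=y\chi_T,\qquad\kappa=\div A-\chi_T,\qquad\Gamma=A\cdot\nabla+\chi_T .
\]
Then $-\Gamma^*=A\cdot\nabla+\kappa$, and
\begin{equation}\label{wts}
\begin{split}
|\chi_T-\chi|+|\nabla A-\chi\,\mathrm{Id}|+|\kappa-2\chi|+\jy\big(|\nabla\chi_T|+|\nabla\kappa|\big)\\
\lesssim\min\big(\chi,\ \alpha\chi+T^{-\alpha}\big).
\end{split}
\end{equation}
We denote by $\mathcal R$ any quantity bounded by
\[
C(\alpha+\varepsilon+\eta)N+CT^{-\alpha}\varepsilon^2 .
\]
All the errors below are estimated by \eqref{wts} and by Lemma \ref{phase}, used with the weights $\chi$ and $1$.

We multiply \eqref{eqw} by $2\bar h$, take the real part and integrate, where
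\[
h=A\cdot\nabla w+i\chi_T\varphi w+e^{i\varphi}q,\qquad q=\kappa u_1+i\chi_Tu_2 .
\]
Equivalently, $h=e^{i\varphi}(\tilde u+i(1+u)\Gamma\varphi)$ with $\tilde u=-\Gamma^*u_1+i\Gamma u_2$.

\smallskip\noindent
\underline{Step 1: the time derivative.}
Since $\partial w=e^{i\varphi}(\partial u+i(1+u)\partial\varphi)$, we have
\[
2\Re(\bar h\,i\partial w)=2(\Gamma^*u_1)\,\partial\vartheta+2\,\partial u_1\,\Gamma\vartheta-2\Re(\bar u\tilde u)\,\partial\varphi+\partial|u|^2\,\Gamma\varphi .
\]
Moreover $-2\Re(\bar u\tilde u)=\Gamma^*|u|^2+O(\chi|u|^2)$. Define
\[
\mathcal J=\int2u_1\Gamma\vartheta+|u|^2\Gamma\varphi .
\]
Lemma \ref{phase} with $\alpha=0$ gives $|\mathcal J|\lesssim T^{1-\alpha}\varepsilon^2$. We have the commutator
\[
\Gamma\partial-\partial\Gamma=\big((v\cdot\nabla)A\big)\cdot\nabla+v\cdot\nabla\chi_T .
\]
Therefore
\begin{equation}\label{s1}
2\Re\int\bar h\,i\partial w=\mathcal J'+2\int\chi\,u_1\,v\cdot\nabla\vartheta+\mathcal R .
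\end{equation}

\noindent
\underline{Step 2: the energy terms.}
Let $Q(h)=2\Re\int(\nabla h\cdot\nabla\bar w+n\bar wh)$. We evaluate $Q$ on the three parts of $h$, using \eqref{id1} and \eqref{id2}:
\begin{align*}
Q(A\cdot\nabla w)&=\int2\sum_{k,l}\partial_kA_l\Re(\partial_lw\,\partial_k\bar w)-e(w)\div A\\
&=-\int\chi\big(|\nabla u_1|^2+|\nabla\vartheta|^2+6u_1^2\big)+\mathcal R,\\
Q(i\chi_T\varphi w)&=2\int\nabla(\chi_T\varphi)\cdot j=2\int\chi\nabla\varphi\cdot\nabla\vartheta+\mathcal R,\\
Q(e^{i\varphi}q)&=\int\chi\big(4|\nabla u_1|^2+2\nabla u_2\cdot\nabla\vartheta+8u_1^2\big)+\mathcal R .
\end{align*}
In the second identity we also used the pointwise bound $|\nabla(\chi_T\varphi)|\lesssim\varepsilon\chi$. Adding up,
\begin{equation}\label{s2}
-2\Re\int\bar h(\Delta w-nw)=Q(h)=\int\chi\big(3|\nabla u_1|^2+|\nabla\vartheta|^2+2u_1^2\big)+\mathcal R .
\end{equation}

\noindent
\underline{Step 3: the potential terms.}
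We have $|h|\lesssim\jy\chi\,g$, where $g=|\nabla w|+|u|+\jy^{-1}|\varphi|$ satisfies $\int\chi g^2\lesssim N$. By Lemma \ref{profile} and \eqref{acc},
\begin{align*}
\int|h|\,|\nabla\lambda|\,|\nabla w|&\lesssim\eta N,\\
\int|h|\,|\Re\dot\lambda|\,|w|&\lesssim N^{1/2}\big\|\jy(1+|u|)\Re\dot\lambda\big\|_{L^2}\lesssim\eta N .
\end{align*}
The rest of $G$ is $\big((\rho-1)n+\Im\dot\lambda\big)w$, a real multiple of $w$. We have
\[
2\Re(\bar hw)=A\cdot\nabla n+O\big(\chi(|u|+|u|^2)\big).
\]
After an integration by parts, the contribution of this part of $G$ is
\[
-\frac12\int\div\big((\rho-1)A\big)\,n^2-\int\div(A\Im\dot\lambda)\,n+O(\eta N).
\]
This is $O(\eta N)$, again by Lemma \ref{profile} and \eqref{acc}. Hence $2\Re\int\bar hG=\mathcal R$.

\smallskip\noindent
\underline{Conclusion.}
Combining Step 3 with \eqref{s1}, \eqref{s2}, \eqref{sound} and \eqref{p3}, we get
\[
\mathcal J'\geq\Big(1-\frac{v^*}{\sqrt2}-C(\alpha+\varepsilon+\eta)\Big)N-CT^{-\alpha}\varepsilon^2 .
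\]
Choose $\alpha,\varepsilon_1,\eta_1>0$ so small that the parenthesis is bounded below by a positive constant. Integrating over $[t,t+T]$ gives $\int_t^{t+T}N\lesssim T^{1-\alpha}\varepsilon^2$. Together with \eqref{acc}, this is \eqref{relax}.
\end{proof}

\appendix

\section{Basic estimates}
\begin{lemma}\label{nonstat}
Let $R$ be large, $R^{-1/2}\leq\delta\leq1$ and $p\geq2$. Let $b$ be smooth and supported in $R^{-1}\leq|\xi|\leq R^{-1/2}$, with $|\nabla^lb|\lesssim|\xi|^{-p-l}$ for $l\leq2$. If $|x|\geq(\sqrt2+\delta/2)|t|$, then
\[
\Big|\int_{\R^3}e^{i(x\cdot\xi\pm t\omega(|\xi|))}b(\xi)\,d\xi\Big|\lesssim\delta^{-4}R^{p-1}|x|^{-2}.
\]
\end{lemma}
\begin{proof}
On the support of $b$ we have $\omega'\leq\sqrt2+C/R\leq\sqrt2+\delta/4$. So the gradient of the phase has size $\gtrsim\delta|x|$. Its derivatives of order $l\geq2$ are $O(|x||\xi|^{1-l})$. On a smooth dyadic piece $|\xi|\sim r$, two integrations by parts give the bound $r^{3-p}(\delta^2r|x|)^{-2}$. It remains to sum over dyadic $r\gtrsim1/R$.
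\end{proof}

The second bound in the next lemma is of the type proved by E. Stein and S. Wainger \cite{SW}. It must hold without a logarithmic loss, since the gain in Lemma \ref{gain} is only logarithmic.

\begin{lemma}\label{oned}
Let $b$ be even, smooth and compactly supported in $[-1,1]\setminus\{0\}$, with $\|b\|_{L^\infty}+\|b'\|_{L^1}\lesssim1$. Set
\[
g(t,s)=\int_\R e^{i(sr-t\omega(r))}b(r)\,dr .
\]
Let $|t|\geq1$. Then $|g(t,s)|\lesssim|t|^{-1}$ for $|s|\leq|t|$, and $\big|\int_{s_1}^{s_2}g(t,s)\,ds\big|\lesssim1$ for all $s_1,s_2$.
\end{lemma}
\begin{proof}
We have $\omega'\geq\sqrt2$, so $|s-t\omega'(r)|\geq(\sqrt2-1)|t|$ when $|s|\leq|t|$. One integration by parts gives the first bound.

Since $\omega$ is odd and $b$ is even, a primitive of $g$ in $s$ is
\[
2\int_0^1\sin(sr-t\omega(r))\,\frac{b(r)}{r}\,dr .
\]
On $r\leq|t|^{-1/3}$ we replace $\omega(r)$ by $\sqrt2\,r$. The error is at most a constant times $\int_0^{|t|^{-1/3}}|t|r^2\,dr\lesssim1$. The resulting integral is bounded, because $b$ has bounded variation and the function $x\mapsto\int_0^x\frac{\sin r}{r}\,dr$ is bounded.

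On a dyadic interval $r\sim r_1\geq|t|^{-1/3}$ we have $\omega''\sim r_1$. Van der Corput's lemma gives the bound $(|t|r_1^3)^{-1/2}$, and these bounds sum to $O(1)$.
\end{proof}

\section{Well-posedness}\label{a:wp}
\begin{proof}[Proof of Lemma \ref{gwp}]
For $u=\psi-1$, the first equation reads
\[
i\partial_tu+\Delta u=2\Re u+u^2+2|u|^2+|u|^2u+W(x-X)(1+u).
\]
For products of $u$ and $\bar u$ we have
\[
\|u^2\|_{W^{1,4/3}}\lesssim\|u\|_{H^1}^2,\qquad\|u^3\|_{W^{1,4/3}}\lesssim\|u\|_{H^1}^2\|u\|_{W^{1,4}},
\]
together with their multilinear versions. The term $W(x-X)(1+u)$ and the force are Lipschitz functions of $(u,X)\in H^1\times\R^3$ as long as $u$ stays bounded in $H^1$. Strichartz estimates therefore give a contraction for
\[
(u,X)\in\big(C_tH^1\cap L_t^{8/3}W^{1,4}\big)\times C^1_t
\]
on a time interval that depends only on $\|u(0)\|_{H^1}$. The solution depends continuously on the data. The same estimates for second derivatives are linear in the highest norm, because $\|\nabla u\|_{L^4}^2\lesssim\|u\|_{L^4}\|\nabla^2u\|_{L^4}$. So $H^2$ regularity persists.

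For $H^2$ solutions, conservation of $\mathcal H$ and $\mathcal P$ follows by differentiation. It extends to $H^1$ solutions by continuous dependence. With $n=|\psi|^2-1$, the inequality
\[
\Big|\int Vn\Big|\leq\tfrac14\|n\|_{L^2}^2+\|W\|_{L^2}^2
\]
gives the stated bound on $\dot X$ and $\E(\psi)$. Finally
\[
\Big|\frac{d}{dt}\|u\|_{L^2}^2\Big|=2\Big|\int(n+V)\Im u\Big|\leq2\|n+V\|_{L^2}\|u\|_{L^2}.
\]
Thus $\|u\|_{H^1}$ grows at most linearly, and the solution is global.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBC} I. Bejenaru, V. Borges, T. Chan, \emph{Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D}, arXiv:2610.22237.

\bibitem{BGS} F. B\'ethuel, P. Gravejat, J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation II}, Comm. Math. Phys. 285 (2009).

\bibitem{BS} F. B\'ethuel, J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 70 (1999).

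\bibitem{EFGSS} D. Egli, J. Fr\"ohlich, Z. Gang, A. Shao, I. M. Sigal, \emph{Hamiltonian dynamics of a particle interacting with a wave field}, Comm. Partial Differential Equations 38 (2013).

\bibitem{FG1} J. Fr\"ohlich, Z. Gang, \emph{Ballistic motion of a tracer particle coupled to a Bose gas}, Adv. Math. 259 (2014).

\bibitem{FG2} J. Fr\"ohlich, Z. Gang, \emph{Emission of Cherenkov radiation as a mechanism for Hamiltonian friction}, Adv. Math. 264 (2014).

\bibitem{FGS1} J. Fr\"ohlich, Z. Gang, A. Soffer, \emph{Some Hamiltonian models of friction}, J. Math. Phys. 52 (2011).

\bibitem{FGS2} J. Fr\"ohlich, Z. Gang, A. Soffer, \emph{Friction in a model of Hamiltonian dynamics}, Comm. Math. Phys. 315 (2012).

\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, \emph{Global solutions for 3D quadratic Schr\"odinger equations}, Int. Math. Res. Not. (2009).

\bibitem{Gr} P. Gravejat, \emph{A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation}, Comm. Math. Phys. 243 (2003).

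\bibitem{GHN} Z. Guo, Z. Hani, K. Nakanishi, \emph{Scattering for the 3D Gross--Pitaevskii equation}, arXiv:1611.08320.

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Scattering theory for the Gross--Pitaevskii equation in three dimensions}, arXiv:0803.3208.

\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017).

\bibitem{La} L. Landau, \emph{Theory of the superfluidity of helium II}, Phys. Rev. 60 (1941).

\bibitem{LM} L. Lassoued, P. Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. 77 (1999).

\bibitem{L1} T. L\'eger, \emph{Global existence and scattering for quadratic NLS with potential in 3D}, arXiv:1804.09865.

\bibitem{L2} T. L\'eger, \emph{3D quadratic NLS equation with electromagnetic perturbations}, arXiv:1903.09838.

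\bibitem{L3} T. L\'eger, \emph{Scattering for a particle interacting with a Bose gas}, Comm. Partial Differential Equations 45 (2020).

\bibitem{Li} M. J. Lighthill, \emph{On sound generated aerodynamically I. General theory}, Proc. Roy. Soc. London A 211 (1952).

\bibitem{Ma} M. Mari\c s, \emph{Nonexistence of supersonic traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, SIAM J. Math. Anal. 40 (2008).

\bibitem{PS} F. Pusateri, A. Soffer, \emph{Bilinear estimates in the presence of a large potential and a critical NLS in 3d}, arXiv:2003.00312.

\bibitem{Si} T. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. 101 (1985).

\bibitem{SW} E. M. Stein, S. Wainger, \emph{The estimation of an integral arising in multiplier transformations}, Studia Math. 35 (1970).

\bibitem{Wa} X. Wang, \emph{Global solution for the 3D quadratic Schr\"odinger equation of $Q(u,\bar u)$ type}, arXiv:1611.05124.

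\end{thebibliography}
\end{document}
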